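# Failure of the Harris Criterion for Ising Models with Weak Columnar Disorder

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the Ising ferromagnet on $\mathbb Z^d\times\mathbb Z$ with bounded random couplings that are constant along the last direction. For $d>4$ the Harris criterion predicts that weak disorder does not change the phase transition. We prove that this prediction fails in high dimensions. However weak the disorder, there is an interval of temperatures on which the Gibbs state is unique and the susceptibility is almost surely finite, while the averaged susceptibility is infinite.

## 1. Ising Models with Columnar Disorder

### 1.1. The Harris criterion and rare regions

A basic question about a critical point is whether it survives a small amount of quenched disorder. The usual answer is the Harris criterion [H]. If the disorder varies independently in $d$ directions and the correlation length exponent of the pure system satisfies $d\nu>2$, the disorder shrinks under coarse graining and should leave the transition unchanged. In the mean field regime $\nu=1/2$, and the condition reads $d>4$.

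This reasoning concerns typical regions. There are also rare regions which are locally ordered while the bulk is not [G]. They matter most when the disorder is constant in one direction, since a rare region is then an infinite cylinder whose correlation length is exponentially large in its cross section. This happens in the McCoy–Wu model [MW, M] and in the random transverse field Ising model, where the special direction is imaginary time. For $d=1$ the susceptibility diverges before the critical point is reached [M, F2], and one speaks of a Griffiths–McCoy phase.

In higher dimensions, simulations [PYRK] and the strong disorder renormalization group [MMHF, KI] point to similar behavior. As noted in [KI], the latter method does not decide what happens at weak disorder. Vojta and Hoyos [VH] argued, by a scaling analysis of the transverse field model, that rare regions may change the transition even for $d>4$, where the Harris criterion holds. The rigorous results known to us in these dimensions establish a disordered phase at weak coupling and an ordered one at strong coupling [CKP, AKN]. If single columns may have very strong couplings, an infinite averaged susceptibility is easy to arrange. For weak bounded disorder, on the other hand, the effect can only take place very close to the critical point.

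We prove here that it does take place, in all sufficiently high dimensions. The irrelevance of the disorder is itself an ingredient of the proof: it lets us come so close to the transition that rare regions become cheap.

### 1.2. The model

Write points of $\mathbb Z^d\times\mathbb Z$ as $x=(z,t)$ and call $t$ time. To each class of nearest neighbor edges modulo time translations attach a random variable $\omega_e\in[-1,1]$. These variables are independent and identically distributed. The spins $\sigma_x=\pm1$ have the formal weight

$$\exp\Big(\sum_{e=uv}K_e\sigma_u\sigma_v+H\sum_x\sigma_x\Big),\qquad K_e=\beta(1+\epsilon\,\omega_e).\tag{1.1}$$

Boundary conditions are free unless stated otherwise. At $H=0$ put

$$G(x,y)=\langle\sigma_x\sigma_y\rangle,\qquad \chi_x=\sum_yG(x,y).$$

$\mathbb P$ and $\mathbb E$ refer to $\omega$. Let $\beta_c(\epsilon)$ be the threshold for almost sure uniqueness of the Gibbs state at $H=0$, and $\beta_\chi(\epsilon)$ the threshold for $\mathbb E\chi_0<\infty$. For the pure model the two coincide [ABF], and we call their common value $\beta_0$.

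## 2. The Result

We assume that $\omega_e$ has a log-concave density $f\in C^\infty(\mathbb R)$ supported in $[-1,1]$. An example is $f(\omega)\propto\exp(-1/(1-\omega^2))$.

**Theorem 2.1.** *Let $d\ge160$ and let $\epsilon>0$ be small enough, depending on $d$ and $f$. There is a nonrandom $\beta_-$, with $|\beta_--\beta_0|\le4\epsilon$, such that:*

*(a) Almost surely, for all $\beta\le\beta_-$, the Gibbs state at $H=0$ is unique and $\chi_x<\infty$ for all $x$.*

*(b) There is $c(\epsilon)>0$ such that, for $\beta\ge\beta_--\epsilon^9$, $t\geq 1$, $u\ge1$ and $0<H\le1$,*

$$\mathbb E\,G(0,(0,t))\ge c(\epsilon)t^{-\sqrt\epsilon},\qquad \mathbb P(\chi_0>u)\ge c(\epsilon)u^{-\sqrt\epsilon},\qquad \mathbb E\langle\sigma_0\rangle_H\ge c(\epsilon)H^{\sqrt\epsilon}.$$

**Corollary 2.2.** *Under these assumptions $\beta_\chi(\epsilon)\le\beta_c(\epsilon)-\epsilon^9$. On the interval $[\beta_--\epsilon^9,\beta_-]$ the spontaneous magnetization vanishes, $\mathbb E\chi_0^{\sqrt\epsilon}=\infty$, and the averaged magnetization is not differentiable at $H=0$.*

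**Remark 2.3.** The tail of $\chi_0$ is usually written $u^{-d/z'}$, with $z'$ the Griffiths dynamical exponent. In this language, $z'$ reaches $d/\sqrt\epsilon$ inside the paramagnetic phase. The bound improves as the disorder gets weaker.

**Remark 2.4.** The number 160 is not optimized. We expect the phenomenon for all $d\ge5$ and all nondegenerate bounded laws, but do not prove this. Nor do we prove that $z'$ diverges at $\beta_c(\epsilon)$ for fixed $\epsilon$. The model (1.1) is the discrete time version of the transverse field model, and we do not treat the continuous time limit.

Section 3 explains the method and lists the inequalities we need. Section 4 deals with typical environments and Section 5 with locally ordered regions. The Theorem and the Corollary are proved in Section 6. The Appendix contains the facts on random currents and paths.

## 3. Outline of the Method

### 3.1. Cost and gain of a rare region

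Suppose that $\beta$ lies a distance $s$ below the transition. Raising the couplings by a multiple of $s$ on $V$ columns has probability about $\exp(-Cs^2\epsilon^{-2}V)$. The resulting cylinder has correlation time $e^{\tau V}$, where $\tau$ is the surface tension. This suggests a decay $t^{-a}$ with

$$a\sim s^2/(\epsilon^2\tau).$$

Mean field theory gives $\tau\sim s^{3/2}$, so $a$ is small once $s\ll\epsilon^4$. This is the argument of [VH].

There are three difficulties in making it rigorous. The transition has to be located far more accurately than by comparison with the pure model, which gives an error $\epsilon$. Next, the Lebowitz–Pfister inequality [LP] yields only $\tau\gtrsim s^2$, and we need an extra factor larger than $\epsilon^{-2}$. Finally, an estimate for one finite cross section has to be extended to arbitrarily large ones. These points are dealt with in Propositions 4.1, 5.1 and 5.3 respectively.

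### 3.2. Scales

We fix

$$L=\lceil\epsilon^{-6}\rceil,\quad s=\epsilon^9,\quad r=\lceil\epsilon^{-10}\rceil,\quad h=\epsilon^{40},\quad R=\lceil\epsilon^{-2d}\rceil,\quad V=R^d,\quad\lambda=\log(1/\epsilon).$$

Let $W=[\beta_0-4\epsilon,\beta_0+4\epsilon]$. As $\beta_0<1$, all couplings lie within $5\epsilon$ of $\beta_0$ when $\beta\in W$. Constants $c,C$ depend only on $d$ and $f$, and $\epsilon$ is always taken small compared to them.

We mostly work on cylinders $\Lambda\times\mathbb Z$ with $\Lambda$ finite. Formulas for finite graphs are applied to $\Lambda\times[-n,n]$, and then $n\to\infty$. The transfer matrix is finite with positive entries, so correlations and their derivatives converge.

### 3.3. Correlation inequalities

We use Griffiths' inequalities freely, as well as the FKG, domain Markov, monotonicity and finite energy properties of the FK representation [Gr]. We also need the following facts.

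(i) In a field $h>0$, let $m_x=\langle\sigma_x\rangle$ and let $F(x,y)=\langle\sigma_x;\sigma_y\rangle$ be the covariance. By [GHS], $m_x$ is concave in $h$, and

$$\sum_yF(x,y)\le \frac{m_x}{h}\le\chi_x,\qquad\langle\sigma_x;\sigma_u\sigma_v\rangle\le F(x,u)m_v+F(x,v)m_u.\tag{3.1}$$

(ii) If $G'(x,y)=\langle\sigma_x\sigma_y\rangle'$ belongs to a ferromagnet with larger couplings and fields than $G$, then [Le]

$$|G'(a,u)G(a,v)-G(a,u)G'(a,v)|\le G'(u,v)-G(u,v).\tag{3.2}$$

(iii) Our cylinders are symmetric under time reflections. Hence $\langle\sigma_{z,0}\sigma_{w,t}\rangle$ is even in $t$ and nonincreasing for $t\ge0$, also in a field [MMS]. By reflection positivity it is a positive semidefinite matrix in $(z,w)$, whose quadratic form is convex in $t\ge0$. Gaussian domination across one time plane [FSS] gives

$$\langle(X_0-X_1)^2\rangle\le C|\Lambda|,\qquad X_t=\sum_{z\in\Lambda}\sigma_{z,t}.\tag{3.3}$$

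(iv) Consider the pure model on $\mathbb Z^{d+1}$ with coupling $K$ near $\beta_0$. For $K<\beta_0$, its two-point function $g$ satisfies $\sum_x g(x)\le C/(\beta_0-K)$ [A] and $0\le\hat g(k)\le C|k|^{-2}$ [FSS]. For $K>\beta_0$, its spontaneous magnetization is at least $c(K-\beta_0)^{1/2}$ [ABF].

### 3.4. Random currents

Consider a ferromagnet on a finite graph. A field is represented by edges to an extra vertex $\mathfrak g$. Let $G_U$ be the two-point function of the subgraph induced by $U$, set to zero if an argument lies outside $U$.

A current $\mathbf n$ has weight $w(\mathbf n)=\prod_eK_e^{\mathbf n_e}/\mathbf n_e!$, and $\partial\mathbf n$ is its set of vertices of odd degree. With $Z=\sum_{\partial\mathbf n=\emptyset}w(\mathbf n)$, and $A$ a list of vertices counted modulo 2, put

$$P^A[E]=Z^{-2}\sum_{\partial\mathbf n_1=A,\ \partial\mathbf n_2=\emptyset}w(\mathbf n_1)w(\mathbf n_2)1_E(\mathbf n_1+\mathbf n_2).$$

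Let $\mathcal C(b)$ be the cluster of $b$ in $\mathbf n_1+\mathbf n_2$, and define

$$N_{ab}(x,y)=\sum_SP^{yb}[\mathcal C(b)=S]\,G_{S^c}(a,x)\ge0.$$

The next lemma collects consequences of the switching lemma. It is proved in the Appendix.

**Lemma 3.1.** *If $G^-$ is the two-point function for couplings $0\le K^-\le K$, then, summing over ordered pairs,*

$$G(x,y)\le G^-(x,y)+\sum_{u,v}G^-(x,u)(K_{uv}-K^-_{uv})G(v,y).\tag{3.4}$$

*Moreover,*

$$P^{yb}[u\in\mathcal C(b)]=G(y,u)G(u,b),\qquad F(x,y)=\sum_SP^\emptyset[\mathcal C(\mathfrak g)=S]\,G_{S^c}(x,y),\tag{3.5}$$

$$\langle\sigma_a\sigma_b;\sigma_x\sigma_y\rangle=N_{ab}(x,y)+N_{ab}(y,x),\tag{3.6}$$

$$N_{ab}(x,y)\ge\Delta_{ab}(x,y):=G(a,x)G(y,b)-G(a,y)G(x,b),\tag{3.7}$$

$$\sum_{S\ni u}P^{yb}[\mathcal C(b)=S]\,G_{S^c}(a,v)\le G(u,y)N_{ab}(v,u).\tag{3.8}$$

When $K^-$ is the restriction of $K$ to a set, (3.4) is the Simon–Lieb inequality [S, Li]. Comparisons between two temperatures are also the basis of [DMPS]. Note that, by (3.6),

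$$\sum_{u\sim v}N_{ab}(v,u)\le C\,\partial_\beta G(a,b),\tag{3.9}$$

where $u\sim v$ denotes lattice neighbors.

## 4. The Typical Environment

### 4.1. Bounds on a torus

Let $\mathbb T=(\mathbb Z/R\mathbb Z)^d$ and consider (1.1) on $\mathbb T\times\mathbb Z$. The quantities $m_x$, $\bar m=\max_xm_x$ and $F$ are taken in the field $h$. The quantities $G$, $\chi_x$ and $\chi^*=\max_x\chi_x$ are taken in zero field. A bar over a kernel means summation over time, as in $\bar F(z,w)=\sum_tF((z,0),(w,t))$.

**Proposition 4.1.** *For all $\omega$, $z$ and $\beta\in W$,*

$$\sum_w\bar F(z,w)^2\le C,\tag{4.1}$$

*and the same holds for $\bar G$ whenever $\chi^*\le1/h$. There are a nonrandom continuous nondecreasing function $M$ and an event $\mathcal G$, with $\mathbb P(\mathcal G)\ge1-e^{-c/\epsilon}$, on which*

$$\tfrac12M(\beta)\le m_x(\beta)\le2M(\beta)\qquad\text{for all }x\text{ and all }\beta\in W.\tag{4.2}$$

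*There is $\beta_*$ with $|\beta_*-\beta_0|\le3\epsilon$ and $M(\beta_*)^2=s$.*

The point $\beta_*$ is our approximation to the transition.

**Proposition 4.2.** *There is a constant $A$ such that, with $\beta_-=\beta_*-4As$ and $\beta_1=\beta_*-2/L$, we have on $\mathcal G$*

$$\chi^*(\beta_-)\le1/h,\qquad\chi^*(\beta_1)\le CL.$$

**Proposition 4.3.** *Statement (a) of Theorem 2.1 holds with this $\beta_-$.*

### 4.2. Proof of Proposition 4.1

Let $g$ be the pure two-point function at coupling $\beta_0-5\epsilon$. Since $\sum g\le C/\epsilon$, there is a radius $\ell\le\epsilon^{-d}$ with $\sum_{|u|_\infty=\ell}g(u)\le C\epsilon^{d-1}$.

Let $x\in U\subset\mathbb T\times\mathbb Z$. Apply (3.4) to $G_U$, with $K^-=\beta_0-5\epsilon$ on the edges of $U$ inside the cube of radius $\ell$ around $x$, and $K^-=0$ elsewhere. This gives

$$G_U(x,y)\le g_\ell(y-x)+\sum_v\kappa(v-x)G_U(v,y),\tag{4.3}$$

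where $g_\ell=g1_{|\cdot|_\infty\le\ell}$ and $\kappa(v)=C\sum_{u\sim v}g_\ell(u)(\epsilon+1_{|u|_\infty=\ell})$. By (3.5), the same inequality holds for $F$.

We have $\kappa\le\kappa_1+\kappa_2$, with $\kappa_1(v)=C\epsilon\sum_{u\sim v}g(u)$ and $\|\kappa_2\|_1\le C\epsilon^{d-1}$. By (iv), $|\hat\kappa_1(k)|\le C\min(1,\epsilon|k|^{-2})$. Plancherel's formula on $\mathbb Z^d$ then yields

$$\|\bar\kappa\|_1\le C,\qquad\|\bar g\|_2\le C,\qquad\|\bar\kappa^{*d}\|_2\le C\epsilon^{d/4}.$$

Iterate (4.3) $d$ times and sum over time. The convolutions do not wrap around the torus, since $\ell\ll R$. The symmetric matrix $\bar F$ has operator norm at most $1/h$, by (3.1). Hence

$$\|\bar F(z,\cdot)\|_2\le C+C\epsilon^{d/4}/h\le C,$$

because $d\ge160$. The argument for $\bar G$ is the same.

By (3.1) and (4.1), the Euclidean gradient in $\omega$ satisfies $|\nabla m_x|\le C\epsilon\,\bar m$. So $\log\bar m$ and the ratios $m_x/\bar m$ are $C\epsilon$-Lipschitz functions of $\omega$. A log-concave law on the line satisfies a Poincaré inequality, and so do its products, with the same constant. This implies exponential concentration [Bob, Led]: each of our functions differs from its mean by more than $1/20$ with probability at most $Ce^{-c/\epsilon}$.

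These functions are also $C/h$-Lipschitz in $\beta$. A union bound over the columns and over a grid of values of $\beta$ therefore gives an event $\mathcal G$, of the stated probability, on which they all stay within $1/10$ of their means throughout $W$. The ratios have a common mean and the largest of them is 1, so they are all at least $4/5$. Thus (4.2) holds with $M=\exp\mathbb E\log\bar m$.

Finally, the free energies per site of the pure model on $\mathbb T\times\mathbb Z$ and on $\mathbb Z^{d+1}$ differ by at most $C/R$. Convexity in the field, (iv) and Griffiths' inequality give

$$M(\beta_0-3\epsilon)\le \frac{Ch}{\epsilon}+\frac{C}{Rh}<\sqrt s,\qquad M(\beta_0+3\epsilon)\ge c\sqrt\epsilon-\frac{C}{Rh}>\sqrt s.$$

This provides $\beta_*$. ∎

### 4.3. Proof of Proposition 4.2

We first show, in the spirit of [ABF, DT], that for a suitable constant $A$ and $\beta\in W$,

$$\chi^*\big(\beta-A\bar m(\beta)^2\big)\le2\bar m(\beta)/h\qquad\text{if }\bar m(\beta)\text{ is small}.\tag{4.4}$$

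Write $\bar m=\bar m(\beta)$, $\beta''=\beta-A\bar m^2$ and $\chi^*=\chi^*(\beta'')$. For any set $S$ and any $\beta'\in[\beta'',\beta]$, the Simon–Lieb inequality gives

$$\chi_x(\beta'')\le1_{x\in S}\,\chi^*+\sum_yG_{S^c}(x,y)+C\chi^*\sum_{u\in S,\ v\sim u}G_{S^c}(x,v),$$

where we have increased $G_{S^c}$ by evaluating it at $\beta'$. Average over $S=\mathcal C(\mathfrak g)$ under $P^\emptyset$ at $(\beta',h)$. By (3.5), (3.8) with $y=b=\mathfrak g$, and (3.9),

$$\chi_x(\beta'')\le\bar m^2\chi^*+\bar m/h+C\chi^*\bar m\,\partial_\beta m_x(\beta').$$

After averaging over $\beta'$, the last term is at most $C\chi^*/A$. Taking $A$ large proves (4.4). Its use at $\beta_*$, where $\bar m^2\le4s$, gives the first claim.

Consequently $\sum_yG(x,y)^2\le C$ for $\beta\in W$ with $\beta\le\beta_-$. We next derive a version of the Aizenman–Graham inequality [AG]. Write

$$G(b,y)G(a,y)=\sum_SP^{yb}[\mathcal C(b)=S]\,G(a,y).$$

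The sets containing $a$ contribute $G(a,b)G(a,y)^2$, by (3.5). For the others, $G(a,y)\le C\sum_{u\in S,v\sim u}G_{S^c}(a,v)G(u,y)$. Using (3.8) and (3.9) and summing over $y$, we get

$$\sum_yG(b,y)G(y,a)\le CG(a,b)+C\partial_\beta G(a,b).$$

Sum over $a$ and average over the column of $b$. By the Schwarz inequality, $\chi_{\rm av}=V^{-1}\sum_z\chi_{(z,0)}$ satisfies $\chi_{\rm av}^2\le C(\chi_{\rm av}+\partial_\beta\chi_{\rm av})$. Integration gives $\chi_{\rm av}(\beta_--1/L)\le CL$. By (3.1) and (4.2), $\bar m(\beta_--1/L)\le ChL$. The second claim now follows from (4.4). ∎

### 4.4. Proof of Proposition 4.3

We use a multiscale analysis of the kind developed in [CKP, K]. Take $\beta=\beta_-$; smaller values follow by monotonicity. For finite $\Lambda\subset\mathbb Z^d$ and $z\in\Lambda$, let $\chi_\Lambda(z)$ be the susceptibility of $(z,0)$ in $\Lambda\times\mathbb Z$, and let

$$\varphi_\Lambda(z)=\sum_{u\in\Lambda\times\mathbb Z,\ v\notin\Lambda\times\mathbb Z}G_{\Lambda\times\mathbb Z}((z,0),u)K_{uv}.$$

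If a cube $\Lambda'\ni z$ and its outer boundary $\partial\Lambda'$ lie in $\Lambda$, the Simon–Lieb inequality gives

$$\varphi_\Lambda(z)\le\varphi_{\Lambda'}(z)\max_{\partial\Lambda'}\varphi_\Lambda.\tag{4.5}$$

Put $\alpha=4d+1$, $R_0=\lfloor R/3\rfloor$ and $R_{n+1}=R_n^\alpha$. Let $\Lambda_n(z)$ be the cube of radius $R_n$ around $z$. Call $z$ *$n$-good* if

$$\varphi_{\Lambda_n(z)}(z)\le\exp(-R_n^{1/2}),\qquad\chi_{\Lambda_n(z)}(z)\le\exp(R_n^{1/4}),$$

and *$n$-bad* otherwise. We claim that

$$p_n:=\mathbb P(0\text{ is }n\text{-bad})\le R_n^{-2\alpha d-2}.\tag{4.6}$$

For $n=0$, embed $\Lambda_0(0)$ and its boundary in $\mathbb T$. On $\mathcal G$ all susceptibilities are at most $1/h$. So every site is the center of a cube of radius at most $C/h$ with $\varphi\le1/2$. Iterating (4.5) gives $\varphi_{\Lambda_0(0)}(0)\le Ch^{-1}2^{-chR_0}$, and (4.6) follows.

For the induction, let $\mathcal B$ be the set of $n$-bad sites in $\Lambda=\Lambda_{n+1}(0)$. By independence, the probability that $\mathcal B$ contains $2\alpha$ sites at mutual distances larger than $2R_n+2$ is at most $(CR_n^{\alpha d}p_n)^{2\alpha}\le R_{n+1}^{-2\alpha d-2}$. Otherwise $\mathcal B$ is covered by $2\alpha$ cubes of radius $2R_n+2$. We show that $0$ is then $(n+1)$-good.

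Let $\ell=\lceil e^{R_n}\rceil$. If $z$ is $n$-good, the Simon–Lieb inequality and monotonicity in time give

$$\langle\sigma_{z,0}\rangle^+_{\Lambda_n(z)\times[-\ell,\ell]}\le e^{-R_n^{1/2}}+Ce^{R_n^{1/4}}/\ell\le2e^{-R_n^{1/2}}.\tag{4.7}$$

Consider the FK measure on $\Lambda\times[-\ell-1,\ell+1]$ with its two ends wired together. By (4.7), with probability at least $1/2$ no point $(z,0)$ with $z\notin\mathcal B$ is connected to the ends. With probability at least $e^{-C|\mathcal B|}$, all edges at $\mathcal B\times\{0\}$ are closed. By FKG, the slab is therefore not crossed with probability at least $\frac12e^{-CR_n^d}$. Applying this to successive slabs, we obtain

$$\max_z\chi_\Lambda(z)\le e^{CR_n^d}\le\exp(R_{n+1}^{1/4}).$$

Next, $\Lambda$ contains an annulus around $0$, of width $cR_{n+1}$, which avoids $\mathcal B$. Use (4.5) once to reach the middle of this annulus, and then $cR_{n+1}/R_n$ times with the cubes $\Lambda_n(z)$. The result is

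$$\varphi_\Lambda(0)\le\exp\big(CR_n^d-cR_{n+1}R_n^{-1/2}\big)\le\exp(-R_{n+1}^{1/2}).$$

This proves (4.6).

By the Borel–Cantelli lemma, almost surely all sites of $\Lambda_{n+1}(0)$ are $n$-good for large $n$. Then (4.7) gives $\langle\sigma_0\rangle^+=0$. The Simon–Lieb inequality gives $\max_z\chi_{\Lambda_{n+1}(0)}(z)\le2\exp(R_n^{1/4})$, and hence

$$\chi_{\Lambda_{n+1}(0)}(0)-\chi_{\Lambda_n(0)}(0)\le2\exp(R_n^{1/4}-R_n^{1/2}).$$

Thus $\chi_0<\infty$. By translation invariance both conclusions hold at every site, and the first implies uniqueness of the Gibbs state. ∎

## 5. Locally Ordered Regions

### 5.1. Bounds on the correlation time

Let $Q$ be the cube of side $R$ obtained by cutting $\mathbb T$ open. In Propositions 5.1 and 5.2 and their proofs, $G$ is the zero field two-point function of $Q\times\mathbb Z$. The quantities $m_x$, $\bar m$ and $F$ still refer to the torus, so that $G\le F+\bar m^2$.

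By (3.7) and (3.9), $\partial_\beta G(a,b)$ controls $\Delta_{ab}$ on pairs of neighbors. The main estimate says that it also controls an average of $\Delta_{ab}$ over distant pairs.

**Proposition 5.1.** *Let $\omega\in\mathcal G$, $\beta\in[\beta_*,\beta_*+1/L]$ and $\bar m(\beta)^2L\le16$. There is a kernel $\Gamma\ge0$ on $Q\times\mathbb Z$, of range $L$ and invariant under time translations, such that for all $a,b$*

$$\sum_{x,y}\Gamma(x,y)\,[\Delta_{ab}(x,y)]_+\le CL\,\partial_\beta G(a,b),\tag{5.1}$$

*and, for every $Y\subset Q$ with $|Y|\ge(1-\epsilon)V$,*

$$\sum_{w,w'\in Y}\ \sum_{\tau\ge1}\tau\,\Gamma((w,0),(w',\tau))\ge cL^{3/2}V.\tag{5.2}$$

Let $\beta_+=\beta_*+C_1\lambda s$ and $T=\lfloor\exp(c_1\epsilon^{-3}s^2V)\rfloor$. We call $Q$ *slow* if, at $\beta_+$, some $z\in Q$ has $G((z,0),(z,T))\ge s^2$. This depends only on the variables $\omega_e$ inside $Q$.

**Proposition 5.2.** *For suitable constants $C_1$ and $c_1>0$, the cube $Q$ is slow on $\mathcal G$.*

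**Proposition 5.3.** *Let $Q_1,\dots,Q_k$ be slow cubes placed side by side in a row. Give the edges inside each $Q_i\times\mathbb Z$ couplings at least $(\beta_++s)(1+\epsilon\omega_e)$, and the edges between cubes couplings at least $\beta_0/2$. Then for every $t\le T^{k/50}$ there is $z\in\bigcup_iQ_i$ with*

$$\langle\sigma_{z,0}\sigma_{z,t}\rangle\ge\tfrac12(kV)^{-2}.$$

### 5.2. Proof of Proposition 5.1

We need a path representation like that of [A], but one which can be cut from either end. To get it we split vertices, as in [F1]. In the torus graph with $\mathfrak g$ included, replace every vertex of degree $n$ by a chain of $n$ vertices joined by infinite couplings. Each vertex of the chain carries one of the original edges, in the same pattern at all times. Correlations are unchanged and all degrees are at most three. The graph $Q\times\mathbb Z$ in zero field is obtained by setting some couplings to zero.

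Let $t_e=\tanh K_e$. For a set $U$ of split vertices, let $\mathcal Z_U$ be the sum of $\prod_e t_e$ over the even subgraphs of $U$. For a self-avoiding path $\gamma\subset U$, with $|\gamma|$ edges, put

$$\rho_U(\gamma)=\frac{\mathcal Z_{U\setminus\gamma}}{\mathcal Z_U}\prod_{e\in\gamma}t_e.$$

These weights have the following properties (see the Appendix).

* **(P1)** $\frac1{32}G_U(p,q)\le\sum_{\gamma:p\to q}\rho_U(\gamma)\le G_U(p,q)$.
* **(P2)** If $\gamma$ consists of two disjoint paths $\gamma_1,\gamma_2$ joined by an edge $e$, then $\rho_U(\gamma)=\rho_U(\gamma_1)\,t_e\,\rho_{U\setminus\gamma_1}(\gamma_2)$.
* **(P3)** $\mathcal Z_{U\setminus\gamma}/\mathcal Z_U$ is nonincreasing in $U$ and in all couplings.

For $U$ in the split version of $Q\times\mathbb Z$, let $\Gamma_U(x,y)$ be the sum of $\rho_U(\gamma)$ over all paths with $|\gamma|\le L$ from the chain of $x$ to the chain of $y$. This kernel is symmetric. We take $\Gamma=\Gamma_{Q\times\mathbb Z}$.

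Let $G_1$ be the zero field two-point function of the torus at $\beta_1$. By (P3), for $|\gamma|\le L$ the weight at $\beta$ is at most $(\beta/\beta_1)^L\le C$ times the weight at $\beta_1$. Hence, for every $U$,

$$\Gamma_U(x,y)\le CG_1(x,y).\tag{5.3}$$

By Propositions 4.1 and 4.2 and the Schwarz inequality,

$$\sum_yG_1(x,y)G(x,y)\le C+CL\bar m^2\le C.\tag{5.4}$$

**Lemma 5.4.** *For $U\subset Q\times\mathbb Z$ and $a,v\in U$,*

$$\sum_x\Gamma_U(v,x)G_U(a,x)\le CL\,G_U(a,v).$$

*Proof.* Fix vertices $p$ and $\hat a$ in the chains of $v$ and $a$. By (P1) it suffices to bound

$$\sum_q\ \sum_{\gamma:p\to q,\ |\gamma|\le L}\ \sum_{\gamma':\hat a\to q}\rho_U(\gamma)\rho_U(\gamma').$$

Let $o$ be the first vertex of $\gamma'$ that lies on $\gamma$. Let $\gamma_1$ be the part of $\gamma$ from $p$ to $o$, let $\gamma_1'$ be the part of $\gamma'$ strictly before $o$, and let $e$ be the edge from $\gamma'_1$ to $o$. If $o=\hat a$, then $\gamma_1'$ and $e$ are absent.

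Sum over the remainders of the two paths. By (P1), (P2) and (5.3), this produces at most $CG_1(o,q)G(o,q)$. Here we used Griffiths' inequality to replace a neighbor of $o$ by $o$. The sum over $q$ is bounded by (5.4). What is left is

$$\rho_U(\gamma_1)\,t_e\,\rho_U(\gamma_1')\le\rho_U(\gamma_1)\,t_e\,\rho_{U\setminus\gamma_1}(\gamma_1').$$

By (P2), the right side is the weight of a self-avoiding path from $p$ to $\hat a$. Each such path arises at most $L+1$ times, since $|\gamma_1|\le L$. Now apply (P1). ∎

Let $x\notin S$ and $y\in S$. Cutting a path from $x$ to $y$ at its first entrance into $S$, we get from (P2), (P3) and (5.3)

$$\Gamma(x,y)\le C\sum_{u\in S,\ v\notin S,\ u\sim v}\Gamma_{S^c}(v,x)G_1(u,y).$$

Insert this into the definition of $N_{ab}$. Using in turn Lemma 5.4, (3.8), (5.4) and (3.9),

$$\begin{aligned}\sum_{x,y}\Gamma(x,y)N_{ab}(x,y)&\le CL\sum_{u\sim v}\sum_yG_1(u,y)\sum_{S\ni u}P^{yb}[\mathcal C(b)=S]\,G_{S^c}(a,v)\\&\le CL\sum_{u\sim v}\sum_yG_1(u,y)G(u,y)N_{ab}(v,u)\le CL\,\partial_\beta G(a,b).\end{aligned}$$

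Together with (3.7), this proves (5.1).

We turn to (5.2). The row sums of $\Gamma$ are at most $CL$, by (5.3). For a lower bound, let $x$ be farther than $L+1$ from the boundary of $Q\times\mathbb Z$. Let $\pi_k$ be the total weight of the paths of length $k$ that start at a fixed vertex of its chain.

Represent $m_x$ by (P1) as a sum over paths to $\mathfrak g$. For $k\le L$, cut each path after $k$ edges, or just before it enters the chain of $\mathfrak g$ if that comes first. By (P3), the weight of the initial piece only increases when we pass to $Q\times\mathbb Z$ in zero field. Thus

$$m_x\le Ch\sum_{j\le k}\pi_j+C\bar m\,\pi_k\le ChL+C\bar m\,\pi_k.$$

Since $m_x\ge\bar m/4$ and $\bar m\ge\sqrt s/2\gg hL$, we get $\pi_k\ge c$. Hence $\sum_y\Gamma(x,y)\ge cL$.

It remains to see that this mass is spread out in time. On the torus at $\beta_1$, convexity and (3.3) give $\langle X_0X_t\rangle\ge\langle X_0^2\rangle-CVt$. On the other hand $\sum_t\langle X_0X_t\rangle\le CLV$. Therefore $\langle X_0X_t\rangle\le\langle X_0^2\rangle\le CV\sqrt L$, and (5.3) yields

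$$\sum_{w,w'}\Gamma((w,0),(w',\tau))\le CV\sqrt L\qquad\text{for every }\tau.$$

The sum of the left side over $\tau$ is at least $cLV$. For a small constant $c'$, the times $|\tau|<c'\sqrt L$ account for at most half of this lower bound. The pairs outside $Y\times Y$ account for at most $C\epsilon LV$. By symmetry, half of the rest has $\tau\ge c'\sqrt L$. This proves (5.2). ∎

### 5.3. Proof of Proposition 5.2

Fix $\omega\in\mathcal G$. Above $\beta_*$ we have $\sqrt s\le M\le1$. So, if $C_1$ is large, $[\beta_*,\beta_+]$ contains two consecutive intervals $I_1,I_2$ of length $s$ on whose union $M$ changes by at most a factor 2. There is thus a number $m\ge\sqrt s$ with

$$m/2\le m_x(\beta)\le4m\qquad\text{for }\beta\in I_1\cup I_2.$$

We compare $Q\times\mathbb Z$ in zero field with a second system $\langle\cdot\rangle'$. This will be either the torus in the field $h$, or $Q\times\mathbb Z$ in a smaller positive field. Put

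$$G'(x,y)=\langle\sigma_x\sigma_y\rangle',\qquad\mu_w=\langle\sigma_{w,0}\rangle',\qquad\mu=\min_w\mu_w,\qquad\theta=G/G'.$$

Give the edge $uv$ of $Q\times\mathbb Z$ the length $\mu^{-4}(G'(u,v)-G(u,v))$, and let $\operatorname{dist}$ be the resulting path distance. Since $G'\ge\mu^2$, (3.2) implies

$$|\theta(a,x)-\theta(a,y)|\le\operatorname{dist}(x,y).\tag{5.5}$$

Given a constant $c_0>0$, call a set $Y\ni z$ *coherent with $z$* at $\beta$ if

$$\mu_w\ge c_0m\quad\text{and}\quad\operatorname{dist}((z,0),(w,t))\le\epsilon\qquad\text{for all }w\in Y,\ 0\le t\le r.$$

**Lemma 5.5.** *Let $I$ be $I_1$ or $I_2$ and let $z\in Q$. Suppose that for all $\beta$ in a subset $I'\subset I$ of measure at least $s/2$ there is a set $Y(\beta)$ coherent with $z$. Assume one of the following.*

*(1) Always $|Y(\beta)|\ge r^d/2$. In this case put $\Xi=sr^d$.*

*(2) Always $|Y(\beta)|\ge(1-\epsilon)V$. In this case put $\Xi=\epsilon^{-3}sV$.*

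*Then at the right end of $I$ we have $G((z,0),(z,n))\ge cm^2$ for all $0\le n\le\exp(c\,\Xi s)$.*

*Proof.* Write $k_w(t)=G((z,0),(w,t))$. By (4.1) and monotonicity in time, $F((z,0),(w,t))\le C/t\le m^2$ for $t\ge r/4$. So there is a constant $B\ge1$ such that

$$G'((z,0),(w,t))\le Bm^2\quad(t\ge r/4),\qquad G'((z,0),(w,t))\ge m^2/B\quad(w\in Y(\beta)).$$

The first bound holds on all of $I$. With convexity it gives

$$k_z(t)-k_z(t+1)\le Cm^2/t\qquad(t\ge r/2).\tag{5.6}$$

Put $\eta=B^{-3}/16$. We claim that for $\beta\in I'$ and $n\ge r$,

$$\eta m^2\le k_z(n)\le2\eta m^2\quad\Longrightarrow\quad\partial_\beta k_z(n)\ge c\,\Xi m^2.\tag{5.7}$$

Let $1\le\tau\le L$. As $L\ll r$, (5.6) gives $k_z(n-\tau)\le3\eta m^2$. By (5.5), invariance of $\operatorname{dist}$ under time translations, and $\theta(a,a)=1$, every $w\in Y(\beta)$ satisfies

$$k_w(n)\ge\Big(\frac\eta B-\epsilon\Big)\frac{m^2}B,\qquad k_w(\tau)\ge(1-\epsilon)\frac{m^2}B,\qquad k_w(n-\tau)\le(3\eta B+\epsilon)Bm^2\le\frac{m^2}{4B}.$$

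Take $a=(z,0)$, $b=(z,n)$ and $w,w'\in Y(\beta)$. We sum $\Delta_{ab}$ along the time axis, as in [LP]. Substituting $t\to n-\tau-t$ in its first term,

$$\begin{aligned}\sum_{t=0}^{n-\tau}\Delta_{ab}\big((w,t),(w',t+\tau)\big)&=\sum_{t=0}^{n-\tau}\big[k_{w'}(t)k_w(n-\tau-t)-k_{w'}(t+\tau)k_w(n-t)\big]\\&\ge k_w(n)\sum_{t=0}^{n-\tau}\big[k_{w'}(t)-k_{w'}(t+\tau)\big]\\&\ge\tau\,k_w(n)\big[k_{w'}(\tau)-k_{w'}(n-\tau)\big]\ \ge\ c\tau m^4.\end{aligned}$$

With $w=w'$ and $\tau=1$, (3.7) and (3.9) give $\partial_\beta k_z(n)\ge cm^4|Y(\beta)|$. This proves (5.7) in case (1), and also in case (2) if $m^2L\ge1$, since there $\Xi=\epsilon^6V$. In the remaining case Proposition 5.1 applies and gives

$$\partial_\beta k_z(n)\ge c\sqrt L\,Vm^4\ge c\,\Xi m^2.$$

Now let $\beta$ increase. At any point of $I'$ we have $k_z(r)\ge(1-\epsilon)m^2/B\ge2\eta m^2$. Suppose that $k_z(n)\ge2\eta m^2$ at some $\beta$, with $n\ge r$. By (5.6), $k_z(n')\ge\eta m^2$ for some $n'\ge(1+c)n$, and this persists for larger $\beta$. By (5.7), $k_z(n')$ reaches $2\eta m^2$ once $\beta$ has passed through a part of $I'$ of measure $C/\Xi$. This step can be repeated $c\,\Xi s$ times. ∎

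We apply the Lemma twice. The first application produces order on the scale $r$, and the second on all of $Q$.

*The interval $I_1$.* Let $\langle\cdot\rangle'$ be the torus in the field $h$. The logarithms of the two partition functions, per unit time, differ by an amount between $0$ and $hV+CR^{d-1}\le2hV$. Integrating the $\beta$-derivative of this difference gives

$$\int_{I_1}\sum_{uv}\big(G'(u,v)-G(u,v)\big)\,d\beta\le ChV,\tag{5.8}$$

where the sum runs over the edges of $Q\times\mathbb Z$ modulo time translations.

For $z$ with $z+[0,r)^d\subset Q$, and $w$ in that cube, let $D(z,w,\beta)$ be the total length of three paths. The first goes from $(z,0)$ to $(w,0)$ by adjusting the coordinates in order. The other two are the time segments of height $r$ above $(z,0)$ and $(w,0)$. Since $\mu\ge\sqrt s/2$, (5.8) shows that the average of $D$ over $z$, $w$ and $\beta$ is at most $Crh/s^3\le C\epsilon^3$.

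By Markov's inequality there is $Y_1\subset Q$, with $|Y_1|\ge(1-\epsilon)V$, such that for each $z\in Y_1$ we have $D\le\epsilon$ for three quarters of the pairs $(w,\beta)$. Case (1) of the Lemma then applies, with $Y(\beta)=\{z\}\cup\{w:D\le\epsilon\}$. Since $cs^2r^d\ge R^3$, we conclude that

$$G((z,0),(z,n))\ge cm^2\qquad\text{for }z\in Y_1,\ \beta\in I_2,\ 0\le n\le e^{R^3}.\tag{5.9}$$

*The interval $I_2$.* Let $\langle\cdot\rangle'$ be $Q\times\mathbb Z$ in the field $h_1=e^{-R^2}$. By (3.1) and monotonicity in time,

$$G((z,0),(z,n))\le\mu_z^2+\frac1{h_1n}.\tag{5.10}$$

So (5.9) gives $\mu_z\ge cm$ on $Y_1$. Griffiths' inequality along a path then gives $\mu\ge e^{-CR}$.

This time both systems live on the same graph, so (5.8) holds on $I_2$ with $h_1$ in place of $h$. Hence, for half of the $\beta\in I_2$, every edge has length at most $e^{CR}h_1V/s\le\epsilon/(dR+r)$. For these $\beta$, the set $Y_1$ is coherent with each of its points. Case (2) of the Lemma shows that $Q$ is slow. ∎

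### 5.4. Proof of Proposition 5.3

We use the FK representation. A *crossing* of a slab $\Lambda\times[t_1,t_2]$ is an open path inside it that joins its two ends. Put

$$j=\lfloor T^{1/20}\rfloor,\qquad n=\lfloor T^{1/10}\rfloor,\qquad\ell=n(n+1),$$

and note that $\log T\ge R^2$.

*Uniqueness of crossings.* Let $\Lambda$ be one cube or two adjacent ones. Under any boundary condition, a slab over $\Lambda$ of height at least $j$ contains two crossings that are not connected inside it with probability at most

$$4V^2(1-e^{-CR})^j\le1/T.\tag{5.11}$$

Indeed, fix the two starting points and reveal the edges level by level. Each time both clusters reach a new level, they are joined within that level with conditional probability at least $e^{-CR}$.

**Lemma 5.6.** *Let $Q$ be slow. Under the free FK measure on $Q\times[0,4\ell]$ at $\beta_++s$, the slab $Q\times[\ell,3\ell]$ is crossed with probability at least $1-\frac12T^{-1/2}$.*

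*Proof.* Let $\phi^0_N$ be the free measure on $Q\times[0,N]$, and $\phi^1_N$ the measure with both ends wired together. A connection from $(z,0)$ to $(z,T)$ crosses $\lfloor T/(4\ell+1)\rfloor$ disjoint slabs of height $4\ell$. Slowness therefore implies, for $\beta\ge\beta_+$,

$$\phi^1_{4\ell}(\text{no crossing})\le C\lambda\ell/T\le T^{-3/4}.\tag{5.12}$$

If the ends are wired separately, the bound holds with an extra factor 2.

To remove the wiring we use an idea of Bodineau [Bod]. The logarithms of the partition functions of $\phi_n^1$ and $\phi_n^0$ differ by at most $CV$. The $\beta$-derivative of the difference is at least $c\sum_e(\phi^1_n(e)-\phi^0_n(e))$, where $\phi(e)$ is the probability that $e$ is open. So this sum is at most $CV/s$ for some $\beta\in[\beta_+,\beta_++s]$, which we fix. Some subslab of height $j$ then contributes at most $CVj/(sn)\le1/4$ to the sum.

Take two measures on $Q\times[0,4\ell]$, one free and one wired at the bottom, with the same condition at the top. Couple them monotonically by revealing edges in order of height with common uniform variables. There are $n$ disjoint slabs of height $n$ below level $\ell$. In each of them, given the past, both conditional laws lie between $\phi_n^0$ and $\phi^1_n$. So, by (5.11), with conditional probability at least $1/2$ the two configurations agree on the chosen subslab and have at most one crossing cluster there.

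On this event, two vertices at the top of the subslab are connected by the revealed edges and the bottom wiring only if they are connected inside the subslab. The two configurations thus induce the same boundary condition, and they agree from then on. Hence the two laws above level $\ell$ differ by at most $2^{-n}$ in total variation.

Do the same at the top end, and combine with (5.12) and monotonicity in $\beta$. ∎

Call a cell $(i,l)$ *good* if $Q_i\times[l\ell,(l+2)\ell]$ is crossed, and all crossings of $(Q_i\cup Q_{i+1})\times[l\ell,(l+1)\ell]$ are connected inside this last slab. Here $Q_{k+1}=\emptyset$. By Lemma 5.6 and (5.11), a cell is bad with probability at most $T^{-1/2}$, conditionally on all edges outside $(Q_i\cup Q_{i+1})\times[(l-1)\ell,(l+3)\ell]$. Any $k$ cells include at least $k/21$ that pairwise satisfy $|i-i'|\ge2$ or $|l-l'|\ge4$. So $k$ given cells are all bad with probability at most $T^{-k/42}$.

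The crossings of neighboring good cells are connected. If $\bigcup_iQ_i\times[0,t]$ is not crossed, planar duality therefore gives a $*$-connected path of bad cells from $i=1$ to $i=k$, within $0\le l\le t$. This has probability at most $(t+1)8^kT^{-k/42}\le1/2$.

Consequently some $z,w$ satisfy $\langle\sigma_{z,0}\sigma_{w,t}\rangle\ge\frac12(kV)^{-2}$. Since this matrix is positive semidefinite, one of its diagonal entries is at least as large. ∎

## 6. Proof of the Main Results

It remains to compute the cost of raising the couplings in a cube.

**Lemma 6.1.** *Let $n\le(d+1)V$ and $0<\delta\le\epsilon$. If $E\subset[-1,1]^n$ has $\mathbb P(\omega\in E)\ge3/4$, then*

$$\mathbb P\big((\omega_e-\delta)_e\in E\big)\ge c\,e^{-Cn\delta^2}.$$

*Proof.* Put $\psi(\omega)=f(\omega+\delta)/f(\omega)$. The left side is at least $\mathbb E[1_E\prod_e\psi(\omega_e)]$.

If $\psi(\omega)<1/2$, log-concavity gives $f(\omega+i\delta)\le2^{-i}f(\omega)$ for all $i\ge1$. Given $N$, choose $i$ with $(1+2^{-i})^N\le3/2$. The $N$-th finite difference of $f$ at $\omega$, with step $i\delta$, is then at least $f(\omega)/2$ in absolute value. Smoothness gives $f(\omega)\le C_N\delta^N$, and so $\mathbb P(\psi<1/2)\le C_N\delta^N$. Taking $N$ large in terms of $d$, we see that $\psi(\omega_e)\ge1/2$ for all $e$ with probability at least $3/4$.

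Let $\xi=\sqrt\psi-1$. As $f\ge0$ has a bounded second derivative, $\sqrt f$ is Lipschitz. Hence

$$\mathbb E\xi^2\le\int\big(\sqrt{f(\cdot+\delta)}-\sqrt f\big)^2=-2\,\mathbb E\xi\le C\delta^2.$$

For $\psi\ge1/2$ we have $\log\psi\ge2\xi-C\xi^2$. By the Chebyshev and Markov inequalities, $\sum_e(2\xi_e-C\xi_e^2)\ge-C(1+n\delta^2)$ with probability at least $3/4$. These two events and $E$ occur together with probability at least $1/4$. ∎

**Proof of Theorem 2.1.** Part (a) is Proposition 4.3. For (b) it suffices, by monotonicity, to take $\beta=\beta_--s$. Choose $\delta=C\lambda s/\epsilon$ so that

$$\beta(1+\epsilon\omega)\ge(\beta_++s)\big(1+\epsilon(\omega-\delta)\big)\qquad\text{for }|\omega|\le1.$$

By Proposition 5.2 and Lemma 6.1, a cube is slow for the shifted variables $\omega_e-\delta$ with probability at least $e^{-C\delta^2V}$. These events are independent for disjoint cubes.

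Given $t\ge2$, take a row of $k=\lceil50\log t/\log T\rceil$ cubes. Proposition 5.3, Griffiths' inequality and translation invariance give, for the model on $\mathbb Z^{d+1}$,

$$\mathbb P\Big(G(0,(0,t))\ge\tfrac12(kV)^{-2}\Big)\ge\frac{e^{-Ck\delta^2V}}{kV}\ge\frac{c(\epsilon)}{\log t}\,t^{-a},\tag{6.1}$$

where

$$a=\frac{C\delta^2V}{\log T}\le\frac{C\lambda^2s^2\epsilon^{-2}}{\epsilon^{-3}s^2}=C\epsilon\lambda^2\le\tfrac13\sqrt\epsilon.$$

On the event in (6.1), $G(0,(0,t))\ge c(\epsilon)/\log^2t$. This gives the first bound in (b). The second follows from $\chi_0\ge t\,G(0,(0,t))$.

For the third, we have $\langle\sigma_0\rangle_H^2\ge G(0,(0,t))-1/(Ht)$, as in (5.10). Taking $t=\lceil H^{-2}\rceil$, we obtain $\mathbb E\langle\sigma_0\rangle_H\ge c(\epsilon)H^{2a}/\log^2(1/H)$ for small $H$. The remaining values of $H$ follow by monotonicity. ∎

**Proof of Corollary 2.2.** Part (a) gives $\beta_c(\epsilon)\ge\beta_-$, and it implies that $\mathbb E\langle\sigma_0\rangle_H\to0$ as $H\downarrow0$ for $\beta\le\beta_-$. The second bound in (b) gives $\mathbb E\chi_0^{\sqrt\epsilon}=\infty$ for $\beta\ge\beta_--\epsilon^9$, and hence $\beta_\chi(\epsilon)\le\beta_--\epsilon^9$. The third excludes differentiability at $H=0$. ∎

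## 7. Appendix: Currents and Paths

### 7.1. Proof of Lemma 3.1

We recall the switching lemma [GHS, A] in the form of [ADS]. Let $\mathbf n_2$ be restricted to a subgraph. In a sum over $\partial\mathbf n_1=A$ and $\partial\mathbf n_2=xy$ of a function of $\mathbf n_1+\mathbf n_2$, one may move the sources $x,y$ to $\mathbf n_1$, provided one inserts the indicator that $\mathbf n_1+\mathbf n_2$ connects $x$ to $y$ in that subgraph. We also use that, once a cluster is fixed to be $S$, the sum over currents factorizes into a sum inside $S$ and a sum inside $S^c$.

For (3.4), replace each edge by two parallel ones, with couplings $K^-$ and $K-K^-$, and restrict $\mathbf n_2$ to the edges of the first kind. By switching, $G(x,y)-G^-(x,y)$ is the normalized weight of the pairs with $\partial\mathbf n_1=xy$ and $\partial\mathbf n_2=\emptyset$ in which edges of the first kind do not connect $x$ to $y$. In such a pair, some edge $e=uv$ of the second kind has $\mathbf n_1(e)\ge1$, with $u$ connected to $x$ by edges of the first kind. Bound the indicator by the sum of $\mathbf n_1(e)$ over these edges. Lowering $\mathbf n_1(e)$ by one produces the factor $K_{uv}-K_{uv}^-$ and the sources $u,v$. Switching $x,u$ back to $\mathbf n_2$ gives (3.4).

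The first identity in (3.5) is the switching lemma. It also gives $F(x,y)=P^{xy}[x\notin\mathcal C(\mathfrak g)]$, and fixing $\mathcal C(\mathfrak g)$ yields the second identity.

Every cluster contains an even number of sources. Fixing either $\mathcal C(b)$ or $\mathcal C(a)$, we find

$$N_{ab}(x,y)=P^{axyb}[a\leftrightarrow x,\ a\not\leftrightarrow b]=\sum_SP^{ax}[\mathcal C(a)=S]\,G_{S^c}(y,b).\tag{7.1}$$

Switching gives $\langle\sigma_a\sigma_b;\sigma_x\sigma_y\rangle=P^{axyb}[a\not\leftrightarrow b]$, which is (3.6). It also gives

$$G(a,x)G(y,b)=N_{ab}(x,y)+P^{axyb}[a,x,y,b\text{ are all connected}].$$

The last term is symmetric in $x,y$. So $\Delta_{ab}(x,y)=N_{ab}(x,y)-N_{ab}(y,x)$, which implies (3.7).

The left side of (3.8) equals $P^{avyb}[a\leftrightarrow v,\ a\not\leftrightarrow b,\ u\leftrightarrow b]$. Fixing $\mathcal C(a)=S$ and applying (3.5) inside $S^c$, we rewrite it as

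$$\sum_SP^{av}[\mathcal C(a)=S]\,G_{S^c}(y,u)G_{S^c}(u,b).$$

By Griffiths' inequality and (7.1), this is at most $G(u,y)N_{ab}(v,u)$. ∎

### 7.2. The path weights

Property (P2) is immediate from the definition. For (P3), note that $\mathcal Z_U/\mathcal Z_{U\setminus\gamma}$ is the expectation of $\prod(1+t_{uv}\sigma_u\sigma_v)$, the product running over the edges that touch $\gamma$, in the model with those edges removed. By Griffiths' inequalities it is nondecreasing in all couplings, and hence in $U$.

For (P1), let $\Pi_U(p,q)$ denote the sum over paths. If $p=q$, it equals $\mathcal Z_{U\setminus p}/\mathcal Z_U\in[1/8,1]$. For $p\ne q$, the high temperature expansion writes $\mathcal Z_UG_U(p,q)$ as a sum over the subgraphs whose odd vertices are $p$ and $q$. These include each disjoint union of a path from $p$ to $q$ and an even subgraph, which gives the upper bound. If $p$ and $q$ have degree at most two, there are no other such subgraphs, because all degrees are at most three. In that case $\Pi_U(p,q)=G_U(p,q)$.

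If $p$ has three neighbors $p_i$, expand in its three edges. The term containing all three is controlled by the Lebowitz four-spin inequality (see [A]), which gives $\langle\sigma_{p_1}\sigma_{p_2}\sigma_{p_3}\sigma_q\rangle\le\sum_i\langle\sigma_{p_i}\sigma_q\rangle$. Thus

$$G_U(p,q)\le2\frac{\mathcal Z_{U\setminus p}}{\mathcal Z_U}\sum_it_{pp_i}G_{U\setminus p}(p_i,q),\qquad\Pi_U(p,q)=\frac{\mathcal Z_{U\setminus p}}{\mathcal Z_U}\sum_it_{pp_i}\Pi_{U\setminus p}(p_i,q).$$

Each $p_i$ has degree at most two in $U\setminus p$. Repeating this at $q$ if necessary reduces the claim to the cases already treated, at the cost of a factor 4. ∎
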